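# Boundary renormalisation of the three-dimensional Anderson model on arbitrary Lipschitz domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gerencsér and Hairer proved that the parabolic Anderson model with white noise on the three-dimensional cube converges if the Neumann condition is corrected by the Robin coefficient $|\log\varepsilon|/8\pi$. We prove convergence with the same counterterm on every bounded Lipschitz domain, together with norm resolvent convergence of the Anderson Hamiltonian. The limit contains an explicit geometric boundary potential $V\in[0,\infty]$, which decides whether the boundary condition survives. It survives on convex, polyhedral and $C^{1,\alpha}$ domains. On a generic star-shaped $C^1$ domain it collapses to the Dirichlet condition. An explicit position-dependent counterterm gives a non-degenerate Robin family on every Lipschitz domain.

## 1. Introduction

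Let $\xi$ be white noise on $\mathbb R^3$, let $\rho\in C_c^\infty(\mathbb R^3)$ have integral one, and put $\xi_\varepsilon=\rho_\varepsilon*\xi$ with $\rho_\varepsilon=\varepsilon^{-3}\rho(\cdot/\varepsilon)$. Let $D\subset\mathbb R^3$ be a bounded Lipschitz domain, with outer normal $n$ and surface measure $\sigma$. We study
$$\partial_tu=\Delta u+(\xi_\varepsilon-C_\varepsilon)u\ \text{ in }D,\qquad \partial_nu=-\beta u\ \text{ on }\partial D.\tag{1.1}$$

### Previous results

Gerencsér and Hairer [GH, Theorem 1.2] proved that on the cube the solutions of (1.1) converge when $\beta=a_\rho+|\log\varepsilon|/8\pi$. Their proof uses regularity structures and the method of images.

Labbé [La] constructed the three-dimensional Anderson Hamiltonian on boxes with Dirichlet or periodic conditions. Matsuda and van Zuijlen [MvZ] constructed the Dirichlet operator on arbitrary bounded domains, and the Neumann operator on Lipschitz domains for more regular noises. They leave three-dimensional white noise with Neumann conditions open, noting that a boundary renormalisation should be needed [MvZ, §1.1]. The recent constructions [HsL, FMM] concern spaces without boundary.

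To my knowledge, the boundary renormalisation of (1.1) was previously established only on the cube.

### New results

Let $G(x)=1/(4\pi|x|)$. Let $K$ be $G$ times a smooth, radial, compactly supported cutoff equal to one near the origin. Suppressing the index $\varepsilon$ on random fields, set
$$X=K*\xi_\varepsilon,\qquad A=|\nabla X|^2-\mathbb E|\nabla X|^2,\qquad Y=K*A,$$
$$C_\varepsilon=\mathbb E|\nabla X|^2+\mathbb E|\nabla Y|^2+4\,\mathbb E[X\,\nabla X\cdot\nabla Y].$$
This is the usual bulk constant, and it does not depend on $D$. After integration by parts, its three terms agree with those in [GH, Remark 1.3] up to convergent constants.

For $\beta\in L^\infty(\sigma)$, let $\mathcal H_\varepsilon(\beta)$ be the self-adjoint operator on $L^2(D)$ with form
$$Q_\varepsilon^\beta(u)=\int_D\big(|\nabla u|^2-(\xi_\varepsilon-C_\varepsilon)u^2\big)+\int_{\partial D}\beta u^2\,d\sigma,\qquad u\in H^1(D).$$
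Restricting the form to $H_0^1(D)$ defines $\mathcal H_\varepsilon^{\rm Dir}$. The solution of (1.1) is $e^{-t\mathcal H_\varepsilon(\beta)}u_0$.

For almost every $x\in\partial D$, let $\Pi_x=\{z:n(x)\cdot(z-x)<0\}$ be the tangent half-space, and define
$$V_\varepsilon(x)=\frac1{8\pi^2}\int_{(D\triangle\Pi_x)\cap\{\varepsilon<|z-x|<1\}}\frac{|n(x)\cdot(z-x)|}{|z-x|^4}\,dz.\tag{1.2}$$
Each $V_\varepsilon$ is bounded, and $V_\varepsilon\uparrow V:=V_0\in[0,\infty]$ as $\varepsilon\downarrow0$. Put
$$\mathcal D_V=\Big\{w\in H^1(D):\int_{\partial D}Vw^2\,d\sigma<\infty\Big\},\qquad \beta_\varepsilon(x)=\frac{|\log\varepsilon|}{8\pi}+a_\rho(n(x)).$$
The continuous function $a_\rho:S^2\to\mathbb R$ is defined in (3.9). It depends only on $\rho$, and **it is constant when $\rho$ is radial**.

**Theorem 1 (operators).** Let $D\subset\mathbb R^3$ be any bounded Lipschitz domain, and let $b_\varepsilon\in\mathbb R$.

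1. If $b_\varepsilon\to b\in(-\infty,\infty]$, then
$$\mathcal H_\varepsilon(\beta_\varepsilon+b_\varepsilon)\to\mathcal H^b,\qquad \mathcal H_\varepsilon(\beta_\varepsilon-V_\varepsilon+b_\varepsilon)\to\widetilde{\mathcal H}^b$$
in the norm resolvent sense, in probability. The limits are bounded below, have compact resolvent, and depend neither on $\rho$ nor on how $b_\varepsilon$ approaches $b$.
2. There is a random function $\Phi$, Hölder continuous on $\overline D$ of every order below $1/2$, such that for finite $b$ the two form domains are $e^\Phi\mathcal D_V$ and $e^\Phi H^1(D)$, respectively. Moreover, $\mathcal H^\infty=\widetilde{\mathcal H}^\infty=\mathcal H^{\rm Dir}:=\lim\mathcal H^{\rm Dir}_\varepsilon$.
3. If $\mathcal D_V=H_0^1(D)$, then $\mathcal H^b=\mathcal H^{\rm Dir}$ for every $b$. Otherwise the $\mathcal H^b$ are pairwise distinct, and the lowest eigenvalue of $\mathcal H_\varepsilon(\beta_\varepsilon+b_\varepsilon)$ tends to $-\infty$ in probability whenever $b_\varepsilon\to-\infty$. For the family with the correction $-V_\varepsilon$, this second alternative always holds.

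**Theorem 2 (parabolic Anderson model).** Consider either convergent family in Theorem 1. The following convergences hold in probability.

1. For $u_0\in L^2(D)$, the solutions of (1.1) converge in $C([0,T];L^2(D))$ for every $T$.
2. Locally uniformly in $t>0$, the heat kernels and their time derivatives converge in $L^p(D\times D)$ for all $p<\infty$. They also converge in $C^\alpha(D';C^\alpha(D'))$ for all $D'\Subset D$ and $\alpha<1/2$.
3. Let $b$ be finite. For the first family, assume also that $V\in L^p(\sigma)$ for all $p<\infty$. Then one may take $D'=\overline D$ in part 2, for all $\alpha<\alpha_D$. Here $\alpha_D>0$ depends only on $D$, and $\alpha_D=1/2$ if $D$ is convex or $C^1$.

In the setting of part 3, solutions therefore converge at positive times in $C^\alpha(\overline D)$ for every initial datum in the dual of $C^\alpha(\overline D)$. This includes Dirac masses.

**Theorem 3 (both alternatives occur).**

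1. If $D$ is convex, a Lipschitz polyhedron, or of class $C^{1,\alpha}$ for some $\alpha>0$, then $V\in L^p(\sigma)$ for all $p<\infty$ and $\mathcal D_V=H^1(D)$.
2. For a dense $G_\delta$ set of positive $f\in C^1(S^2)$, the domain $D_f=\{t\omega:\omega\in S^2,\ 0\le t<f(\omega)\}$ has $V=\infty$ almost everywhere. On these domains $\mathcal H^b=\mathcal H^{\rm Dir}$ for every $b$.

This paper does not address the $\Phi^4_3$ results of [GH]. At $t=0$ it uses the $L^2$ topology, whereas [GH] use Hölder topologies.

### Method and conventions

We first remove the bulk singularity by an exponential transform. This idea is due to Hairer and Labbé [HL], and was used for quadratic forms in [GUZ, MvZ]. It leaves a critical boundary potential, which we cancel approximately with an explicit single layer potential. No Green function of $D$ is needed.

The errors are controlled by square functions measuring the flatness of $\partial D$, in the spirit of Dorronsoro [Do] and Jones [Jo], and by a paraproduct estimate of Coifman–Meyer type. Lower-order terms are written in divergence form, as in Maz'ya–Verbitsky [MV].

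In Sections 2–4, an $\varepsilon$-dependent object *converges* if it converges in probability, as $\varepsilon\to0$, to a limit independent of $\rho$. Implicit constants never depend on $\varepsilon$. Exponents $\alpha\pm$ allow an arbitrarily small loss, and $\langle k\rangle=1+|k|$.

Fix an open ball $O\supset\overline D$. Write $d(x)=\operatorname{dist}(x,\partial D)$ and $s=1_D-1_{D^c}$. Sums over $r$ run over $2^{\mathbb Z}$. Fix a smooth $\chi$ supported in $\{1/4\le|x|\le1\}$ with $\sum_r\chi(x/r)=1$ for $x\ne0$.

We use that $\sigma(B(x,r))\lesssim r^2$ and that $d^{-\delta}\in L^1(O)$ for $\delta<1$. The Hardy–Littlewood–Sobolev (HLS) inequality, applied in charts, gives
$$\iint\frac{|f(y)f(z)|}{|y-z|}\,d\sigma(y)\,d\sigma(z)\lesssim\|f\|_{L^{4/3}(\sigma)}^2.\tag{1.3}$$

## 2. The bulk fields

The material of this section is standard. We include it to have exactly the statements we need.

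We have $-\Delta K=\delta_0+K_0$ with $K_0\in C_c^\infty$. Applying $\Delta^2$ and elliptic regularity shows that $K*K+|x|/8\pi$ is smooth. Consequently the covariance
$$\Gamma_{\varepsilon,\varepsilon'}(x-y)=\mathbb E[\nabla X_\varepsilon(x)\otimes\nabla X_{\varepsilon'}(y)]$$
is a mollification of a compactly supported kernel that differs by a smooth function from
$$\Gamma^\circ(x)=\frac1{8\pi}\Big(\frac I{|x|}-\frac{x\otimes x}{|x|^3}\Big).$$
In particular,
$$|\nabla^j\Gamma_{\varepsilon,\varepsilon'}(x)|\lesssim|x|^{-1-j},\tag{2.1}$$
and $\Gamma_{\varepsilon,\varepsilon'}$ converges smoothly away from zero as $\varepsilon,\varepsilon'\to0$. This remains true if the two fields use different mollifiers. Write $\Gamma_\varepsilon=\Gamma_{\varepsilon,\varepsilon}$; this function is even.

**Lemma 2.1.** Put $W=X+Y$ and $\zeta=e^{2W}(\xi_\varepsilon-C_\varepsilon+\Delta W+|\nabla W|^2)$. Then $X$, $Y$ and $\zeta$ converge locally in $C^{1/2-}$, $C^{1-}$ and $C^{-1/2-}$, respectively.

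*Proof.* All kernels have compact support. We may therefore periodise the noise on a large torus without changing $C_\varepsilon$ or the fields on a given ball.

We use the usual consequence of hypercontractivity and Besov embedding; see [MWX]. Suppose the Fourier kernels of a stationary field in a fixed Wiener chaos converge pointwise, and have an $\varepsilon$-independent majorant $f$ with
$$\sum_{k_1+\dots+k_j=k}f(k_1,\dots,k_j)^2\lesssim\langle k\rangle^{-3-2\alpha+}.$$
Then the field converges in $C^{\alpha-}$. We call the left side the density. We also use $|\widehat K(k)|\lesssim\langle k\rangle^{-2}$, $|\nabla\widehat K(k)|\lesssim\langle k\rangle^{-3}$, and
$$\sum_l\langle l\rangle^{-a}\langle k-l\rangle^{-a'}\lesssim\langle k\rangle^{3-a-a'+}\qquad(a,a'\le3<a+a').$$

The fields $X$, $A$, $Y$ have densities $\lesssim\langle k\rangle^{-4}$, $\langle k\rangle^{-1+}$, $\langle k\rangle^{-5+}$. The kernel of $Y$ is $O(\langle k_1\rangle^{-1}\langle k_2\rangle^{-1}\langle k_1+k_2\rangle^{-2})$.

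Decompose $\Xi=\nabla X\cdot\nabla Y=\Xi_3+\Xi_1$ into chaoses. The density of $\Xi_3$ is $\lesssim\langle k\rangle^{-2+}$. Up to a constant, the kernel of $\Xi_1$ is
$$\widehat\rho(\varepsilon k)\widehat K(k)\sum_l|\widehat\rho(\varepsilon l)|^2\widehat K(l)^2\,(k\cdot l)\;l\cdot\big[(k+l)\widehat K(k+l)-l\widehat K(l)\big],$$
where the subtracted term sums to zero by oddness. Splitting at $|l|=2|k|$ bounds this by $\langle k\rangle^{-1+}$. So $\Xi$ converges in $C^{-1/2-}$.

Let $\circ$ denote the resonant product. Its multiplier $\pi(l,l')$ vanishes unless $\langle l\rangle\asymp\langle l'\rangle$. Also $\pi(-l,l+k)=1$ if $k=0$ or $|l|\ge C\langle k\rangle$. Every nonconstant chaos component of $|\nabla Y|^2$ and of $X\circ\Xi$ has density $\lesssim\langle k\rangle^{-3+}$, as the following list shows. In second chaos terms, $k=k_1+k_2$.

- For the two fourth chaos components, use the convolution inequality and the support of $\pi$.
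- The second chaos kernel of $|\nabla Y|^2$ is bounded, using Cauchy–Schwarz, by
$$\langle k_1\rangle^{-1}\langle k_2\rangle^{-1}\sum_l\langle l\rangle^{-2}\langle k_1+l\rangle^{-1}\langle k_2-l\rangle^{-1}\lesssim\langle k_1\rangle^{-3/2+}\langle k_2\rangle^{-3/2+}.$$
The second chaos kernel of $X\circ\Xi_1$ obeys the same final bound.
- Contracting $X$ with the factor $\nabla X$ of $\Xi_3$ multiplies the kernel of $\nabla Y$ by $\sum_l l\,\widehat K(l)^2|\widehat\rho(\varepsilon l)|^2\pi(-l,l+k)$. By oddness we may replace $\pi$ by $\pi-1$, so this factor is $O(\langle k\rangle^{0+})$.
- Contracting $X$ with a noise in the factor $\nabla Y$ of $\Xi_3$ gives at most
$$\langle k_1\rangle^{-1}\langle k_2\rangle^{-1}\sum_{\langle l\rangle\gtrsim\langle k\rangle}\langle l\rangle^{-3}\langle l+k_1\rangle^{-1}\lesssim\langle k\rangle^{-1/2}\langle k_1\rangle^{-3/2+}\langle k_2\rangle^{-1}.$$

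All kernels converge by dominated convergence. Thus $S=4X\circ\Xi+|\nabla Y|^2-C'_\varepsilon$ converges in $C^{0-}$, where $C_\varepsilon'=C_\varepsilon-\mathbb E|\nabla X|^2$.

By the paralinearisation and commutator estimates of [GIP, §2], the expression $\mathcal C=e^{2X}\circ\Xi-2e^{2X}(X\circ\Xi)$ depends continuously on $(X,\Xi)\in C^{1/2-}\times C^{-1/2-}$, with values in $C^{1/2-}$. Hence
$$e^{2X}(2\Xi+|\nabla Y|^2-C'_\varepsilon)=2(e^{2X}\Xi-e^{2X}\circ\Xi)+2\mathcal C+e^{2X}S$$
converges in $C^{-1/2-}$, since the first term is a sum of two paraproducts. Finally,
$$\zeta=e^{2Y}e^{2X}\big(2\Xi+|\nabla Y|^2-C_\varepsilon'-K_0*(\xi_\varepsilon+A)\big),$$
and multiplication is continuous on $C^{1-}\times C^{-1/2-}$. ∎

## 3. Deterministic estimates on a Lipschitz boundary

### 3.1. A square function

Let $x_0\in\partial D$ and let $\ell$ be small. After a rigid motion, $x_0=0$ and $D$ coincides in $B(0,3\ell)$ with a subgraph $\{(x',x_3):x_3<\varphi(x')\}$. Multiplying $\varphi$ by a cutoff, we may assume that
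$$\|\nabla\varphi\|_{L^\infty(\mathbb R^2)}\lesssim1,\qquad\|\nabla\varphi\|_{L^2(\mathbb R^2)}\lesssim\ell.$$
We call this a chart of size $\ell$.

Let $\theta$ be the standard Gaussian density on $\mathbb R^2$, and write $\bar u=u/|u|$. For $x,u\in\mathbb R^2$ define
$$p_u(x)=\frac{\varphi(x+u)-\varphi(x)}{|u|},\qquad m_r(x)=\int\theta(y)\nabla\varphi(x+ry)\,dy,\qquad e_{r,u}=p_{ru}-m_r\cdot\bar u.$$
We use the dual pair of norms
$$\|f\|_{r,\pm}^2=\int|\widehat f(k)|^2\big(r|k|+(r|k|)^{-1}\big)^{\pm1/2}\,dk.$$

With $h(t)=(e^{it}-1)/(it)$, we have $\widehat{p_u}(k)=i(k\cdot\bar u)h(k\cdot u)\widehat\varphi(k)$. Therefore, with $t=r|k|$,
$$|\widehat{e_{r,u}}(k)|\lesssim|k||\widehat\varphi(k)|\min\Big(t\langle u\rangle,\ 1,\ \frac1{t\min(|u|,1)}\Big).$$
Summing geometric series gives
$$\sum_r\|e_{r,u}\|_{L^2}^2\lesssim\sum_r\|e_{r,u}\|_{r,+}^2\lesssim\ell^2\big(|u|+|u|^{-1}\big)^{1/2}.\tag{3.1}$$

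### 3.2. A Carleson estimate

For smooth compactly supported $\psi$, put
$$T\psi(z)=\int s(y)\,\nabla G(y-z)\cdot\nabla\psi(y)\,dy.$$
If $z\notin\operatorname{supp}\psi$, the divergence theorem gives
$$T\psi(z)=2\int_{\partial D}\psi(y)\,n(y)\cdot\nabla G(y-z)\,d\sigma(y).\tag{3.2}$$
For $x\in O\setminus\partial D$ and $z\in\partial D$, define componentwise
$$\psi_{x,r}(y)=\chi\Big(\frac{x-y}r\Big)\nabla G(x-y),\qquad\kappa_x(z)=\sum_rT\psi_{x,r}(z).$$
By (3.2), only the scales $d(x)\le r\lesssim1$ contribute.

**Lemma 3.1.** For $\delta\in(0,1)$ we have $|\kappa_x(z)|\lesssim d(x)^{-\delta}|x-z|^{\delta-2}$. For every ball $B$ of radius $\ell\le1$,
$$\int_{B\cap O}\|\kappa_x\|_{L^{4/3}(\sigma)}^2\,dx\lesssim\ell^2.$$

*Proof.* Use (3.2) when $|x-z|>2r$, and the definition of $T$ otherwise. This gives
$$|T\psi_{x,r}(z)|\lesssim(r+|x-z|)^{-2},\tag{3.3}$$
which implies the first claim. It also gives $\|T\psi_{x,r}\|_{4/3}\lesssim r^{-1/2}$, and so $\|\kappa_x\|_{4/3}^2\lesssim1/d(x)$. This settles balls at distance at least $\ell$ from $\partial D$. By covering, it remains to treat $B=B(0,\ell)$ in a chart of size $\ell$.

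Let $x\in B$, $r\le\ell$ and $z\in\partial D\cap B(0,3\ell)$. Put $\psi=r^2\psi_{x,r}$, so that $|\nabla\psi|\lesssim1/r$, and put $v=(x'-z')/r$.

*Case $|v|\le4$.* If $D$ is replaced by a half-space with $z$ on its boundary, then $T\psi(z)=0$. Indeed, the radial integral is the same in every direction from $z$, and $s$ is odd about $z$. Subtracting the half-space of slope $m_r(z')$ gives
$$|T\psi(z)|\lesssim\vartheta_r(z',v):=\int_{|u|\le5}|e_{r,u}(z')|\,\frac{du}{|u|}.$$

*Case $|v|>4$.* Write $y'=z'+t\omega$ with $\omega\in S^1$, and $y=(y',\varphi(y'))$. Then
$$\varphi(y')-\varphi(z')-\nabla\varphi(y')\cdot(y'-z')=-t^2\,\partial_tp_{t\omega}(z').$$
With $f(p)=p/\sqrt{1+p^2}$, formula (3.2) becomes
$$T\psi(z)=\frac1{2\pi}\int_{S^1}\int_0^\infty\psi(y)\,\partial_t\big[f(p_{t\omega}(z'))-f(p_{r|v|\omega}(z'))\big]\,dt\,d\omega.$$
Integrating by parts in $t$ gives
$$|T\psi(z)|\lesssim\vartheta_r(z',v):=\frac1{|v|}\int_{|u-v|\le1}|p_{ru}(z')-p_{r|v|\bar u}(z')|\,du.$$
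Since $|h(t)|+|h'(t)|\lesssim\langle t\rangle^{-1}$, for these $u$ we have
$$\big|h(t)-h(t|v|/|u|)\big|\lesssim\min\big(|t|/|v|,\ 1/|v|,\ 1/|t|\big).$$
The squares of this bound sum over dyadic scales to $O(|v|^{-2}\log|v|)$.

Using (3.1) in the first case and Plancherel's theorem in the second, we obtain
$$\sum_r\|\vartheta_r(\cdot,v)\|_{L^2}^2\lesssim\ell^2\langle v\rangle^{-4}\log(2+|v|).\tag{3.4}$$

Apply Hölder's inequality in $v$, using that $\langle v\rangle^{-3}$ is integrable on $\mathbb R^2$. For $z\notin B(0,3\ell)$ use (3.3). The result is
$$\|T\psi_{x,r}\|_{4/3}^2\lesssim\frac{\gamma_r(x')^2}r,\qquad\gamma_r(x')^2:=\frac r\ell+\int\vartheta_r(x'-rv,v)^2\langle v\rangle^{3/2}\,dv.$$
By (3.4), $\sum_{r\le\ell}\int_{|x'|<\ell}\gamma_r^2\lesssim\ell^2$. By Cauchy–Schwarz in $r$,
$$\|\kappa_x\|_{4/3}^2\lesssim\frac1\ell+\sum_{d(x)\le r\le\ell}\frac{\gamma_r(x')^2}{\sqrt{r\,d(x)}}.$$
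On $B$ we have $d(x)\asymp|x_3-\varphi(x')|$, so $\int_{d\le r}(rd)^{-1/2}\,dx_3\lesssim1$. Integrating in $x'$ finishes the proof. ∎

### 3.3. Cancellation between scales

Call a family of functions $c_\varepsilon$ on $\partial D$ *admissible* if it converges in $L^1(\sigma)$ and, for every $\delta>0$,
$$\int_{B(x,r)}|c_\varepsilon|\,d\sigma\lesssim r^{2-\delta}\qquad(x\in\mathbb R^3,\ r\le1).$$
A family that converges in every $L^p(\sigma)$, $p<\infty$, is admissible. Define
$$\tau(x,z)=\int s(y)\,\nabla G(y-x)\cdot\nabla G(y-z)\,dy,$$
and note that $|\tau(x,z)|\lesssim|x-z|^{-1}$.

**Lemma 3.2.** The family
$$c_\varepsilon(x)=\int_{\partial D}\tau(x,z)\,n(x)\cdot\Gamma_\varepsilon(z-x)n(z)\,d\sigma(z)$$
is admissible.

Taking absolute values would only give $|c_\varepsilon|\lesssim|\log\varepsilon|$.

*Proof.* **Step 1: reduction.** Insert $\chi((z-x)/r)$ to write $c_\varepsilon=\sum_rc_{\varepsilon,r}$. We have $|c_{\varepsilon,r}|\lesssim1$, and each $c_{\varepsilon,r}$ converges uniformly. In a chart of size $\ell$, put
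$$\varpi(u)=|u|^{-1}\langle u\rangle^{-2},\qquad\eta_r=\int_{\mathbb R^2}\varpi(u)\|e_{r,u}\|_{r,+}^2\,du.$$
By (3.1), $\sum_r\eta_r\lesssim\ell^2$. We shall prove that for $r_1\le\ell$,
$$\Big\|\sum_{r\le r_1}c_{\varepsilon,r}\Big\|_{L^1(\partial D\cap B(0,\ell))}\lesssim\ell r_1+\ell\Big(\sum_{r\le r_1}\eta_r\Big)^{1/2}.\tag{3.5}$$
This suffices. Letting $r_1\to0$ in finitely many charts gives convergence in $L^1$. Taking $r_1=\ell$ gives $\int_{B(0,\ell)}|c_\varepsilon|\,d\sigma\lesssim\ell^2(1+|\log\ell|)$.

Replacing $D$ by the entire subgraph of $\varphi$ changes $\tau$ by $O(1/\ell)$ on $B(0,2\ell)^2$. This accounts for the term $\ell r_1$ in (3.5), and we make this replacement from now on.

Identify boundary points with their horizontal coordinates, so that $n\,d\sigma=(-\nabla\varphi,1)\,dx$. By duality, it suffices to bound $\sum_{r\le r_1}I_r$, where
$$I_r=\iint f_1(x)f_2(z)\,M_r(w,p_{rw}(x))\,r\tau(x,z)\,dw\,dx,\qquad z=x+rw.$$
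Here $\|f_i\|_\infty\lesssim1$ and $\|f_i\|_2\lesssim\ell$, and $M_r(w,p)$ is an entry of $r\chi(w,|w|p)\,\Gamma_\varepsilon(rw,r|w|p)$. For bounded $p$, the function $M_r$ is supported in a fixed annulus $c\le|w|\le1$. By (2.1), its derivatives are bounded uniformly in $r$ and $\varepsilon$.

**Step 2: expansion about a plane.** Write $v=u-w$. Integrating first in the vertical direction gives
$$r\tau(x,z)=\int_{\mathbb R^2}F\big(u,v;p_{ru}(x),p_{rv}(z)\big)\,du,$$
$$F(u,v;p,q)=\int_{\mathbb R}\operatorname{sgn}(t)\,\nabla G(u,|u|p-t)\cdot\nabla G(v,|v|q-t)\,dt.$$
For bounded $p,q$, the function $F$ and all its $(p,q)$-derivatives are bounded by a constant times
$$\int_{\mathbb R}\frac{dt}{(|u|+|t|)^2(|v|+|t|)^2}\lesssim\Omega(u,v):=\frac1{|u||v|(|u|+|v|)}.$$
A derivative in $u$ or $v$ costs a further factor $1/|u|$ or $1/|v|$. When $w$ lies in the annulus, $\Omega(u,v)\lesssim\varpi(u)(1+|v|^{-1})$, the same holds with $u$ and $v$ exchanged, and $\int\Omega\,du\lesssim1$.

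If the boundary is a plane, reflection in that plane shows that $\tau(x,z)=0$. Thus
$$\int F(u,v;m\cdot\bar u,m\cdot\bar v)\,du=0\qquad\text{for all }m\in\mathbb R^2.$$
Take $m=m_r(x)$. Let $F_p,F_q$ be the partial derivatives at $(p,q)=(m\cdot\bar u,m\cdot\bar v)$. Taylor's formula gives
$$r\tau(x,z)=\int\Big[F_p\,e_{r,u}(x)+F_q\,e_{r,v}(z)+F_q\,\bar v\cdot(m_r(z)-m_r(x))\Big]du+O(\mathcal E),\tag{3.6}$$
where
$$\mathcal E=e_{r,w}(x)^2+|m_r(z)-m_r(x)|^2+\int\Omega(u,v)\big(e_{r,u}(x)^2+e_{r,v}(z)^2\big)\,du.$$
Integration by parts gives the identity
$$m_r(z)-m_r(x)=\int\big(\nabla\theta(u)-\nabla\theta(u-w)\big)\,|u|\,e_{r,u}(x)\,du.\tag{3.7}$$
Hence the integral of $\mathcal E$ over $x\in\mathbb R^2$ and $w$ in the annulus is $O(\eta_r)$.

Multiply (3.6) by $M_r$. At a further cost $O(\mathcal E)$, we may replace $p_{rw}(x)$ by $m\cdot\bar w$ in $M_r$, and replace $m$ by $m_r(z)$ in the coefficient of $e_{r,v}(z)$. In the term containing $e_{r,v}(z)$, take $(z,-w,v)$ as the new variables $(x,w,u)$. In the third term of (3.6), use (3.7).

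It follows that $I_r$ equals $O(\eta_r)$ plus three expressions of the form
$$\iiint f_1(x)f_2(x+rw)\,L_r(m_r(x),w,u)\,e_{r,u}(x)\,dw\,du\,dx,\tag{3.8}$$
possibly with $f_1$ and $f_2$ exchanged. Each $L_r$ is smooth in $m$. For bounded $m$, it and each of its $m$-derivatives satisfy
$$\int|L_r(m,w,u)|\,dw\lesssim\varpi(u),\qquad\int|L_r(m,w+y,u)-L_r(m,w,u)|\,dw\lesssim\varpi(u)|y|^{1/2}.$$
For the first two terms, these bounds follow from $|L_r|\lesssim\varpi(u)(1+|u-w|^{-1})$ and $|\nabla_wL_r|\lesssim\varpi(u)(1+|u-w|^{-2})$. For the third, apply the same bounds to $M_rF_q\bar v$, integrate out its variable $u$, and multiply by the smooth, rapidly decreasing kernel in (3.7).

**Step 3: the linear terms.** Multiply $L_r$ by a smooth cutoff in $m$ that equals one on the range of $m_r$, and expand in a Fourier series:
$$L_r(m,w,u)=\varpi(u)\sum_l\langle l\rangle^{-4}e^{il\cdot m}\,k_{r,l,u}(w).$$
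Here $l$ runs over a planar lattice. The bounds of Step 2 give $\|k_{r,l,u}\|_{L^1}\lesssim1$ and $|\widehat{k_{r,l,u}}|\lesssim\langle\cdot\rangle^{-1/2}$. Fix $l$ and $u$, and put
$$A_r(x)=e^{il\cdot m_r(x)}\int k_{r,l,u}(w)f_2(x+rw)\,dw.$$
Then $|A_r|\lesssim1$. Apply Plancherel's theorem to the increments of $m_r$ and of the integral. Since $\sum_r\min(r|k||y|,1)^2\langle rk\rangle^{-1}\lesssim\log(2+|y|)$, we get
$$\sum_r\|A_r(\cdot+ry)-A_r\|_2^2\lesssim\langle l\rangle^2\ell^2\log(2+|y|).$$

Let $\Delta_t$ be a Littlewood–Paley block at length scale $t$, with kernel $t^{-2}q(\cdot/t)$ for a fixed Schwartz function $q$. Commuting it with $A_r$ gives
$$\|\Delta_t(f_1A_r)\|_2\lesssim\|\Delta_tf_1\|_2+\|f_1\|_\infty\int|q(y)|\,\|A_r(\cdot-ty)-A_r\|_2\,dy.$$
Taking $t=2^jr$ and summing, we find
$$\sum_r\|f_1A_r\|_{r,-}^2\lesssim\sum_{j\in\mathbb Z}2^{-|j|/2}\sum_r\|\Delta_{2^jr}(f_1A_r)\|_2^2\lesssim\langle l\rangle^2\ell^2\sum_j2^{-|j|/2}(1+|j|).$$
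By duality of the two norms and Cauchy–Schwarz, the sum of (3.8) over $r\le r_1$ is therefore bounded by a constant times
$$\ell\sum_l\langle l\rangle^{-3}\int\varpi(u)\Big(\sum_{r\le r_1}\|e_{r,u}\|_{r,+}^2\Big)^{1/2}du\lesssim\ell\Big(\sum_{r\le r_1}\eta_r\Big)^{1/2}.$$
The errors $O(\eta_r)$ obey the same bound, because $\sum_r\eta_r\lesssim\ell^2$. This proves (3.5). ∎

### 3.4. The counterterm

For $\nu\in S^2$ and $w\in\mathbb R^3$, let
$$j(w,\nu)=\operatorname{div}\big(2G\,(\Gamma^\circ*\rho*\rho(-\cdot))\,\nu\big)(w).$$
The field $w(w\cdot\nu)/|w|^4$ is divergence free away from zero. So the unmollified version of $j$ is
$$j_0(w,\nu)=\operatorname{div}(2G\,\Gamma^\circ\nu)(w)=-\frac{\nu\cdot w}{8\pi^2|w|^4}.$$
The difference $j_1=j-1_{|w|>1}\,j_0$ is $O(|w|^{-2}\langle w\rangle^{-2})$, and hence integrable. Define
$$a_\rho(\nu)=\int_{w\cdot\nu<0}j_1(w,\nu)\,dw.\tag{3.9}$$
This is continuous in $\nu$. For radial $\rho$ it is constant, by rotation invariance.

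**Lemma 3.3.** Let
$$\Sigma_\varepsilon(x)=2\int_{\partial D}\big(G(z-x)-\tau(x,z)\big)\,n(x)\cdot\Gamma_\varepsilon(z-x)n(z)\,d\sigma(z).$$
Then $\Sigma_\varepsilon-\beta_\varepsilon+V_\varepsilon$ is admissible.

*Proof.* Lemma 3.2 handles the term containing $\tau$. In the other term, the smooth part of $\Gamma_\varepsilon$ contributes a uniformly convergent function. With $\nu=n(x)$, the divergence theorem and scaling turn what remains into
$$\int_{(D-x)/\varepsilon}j_1(w,\nu)\,dw+\int_{(D-x)\cap\{|w|>\varepsilon\}}j_0(w,\nu)\,dw.$$
The first integral is bounded. It tends to $a_\rho(\nu)$ wherever $\partial D$ has a tangent plane, and hence in every $L^p(\sigma)$.

In the second integral, the region $|w|\ge1$ contributes a bounded function independent of $\varepsilon$ and $\rho$. On $\varepsilon<|w|<1$ we compare with the half-space $\{w\cdot\nu<0\}$, which contributes exactly $|\log\varepsilon|/8\pi$. Since $j_0$ is positive on this half-space and negative on its complement, the difference is exactly $-V_\varepsilon(x)$. ∎

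## 4. A normal form for the quadratic form

For $\lambda\in(0,2)$, consider the Morrey norm
$$\|F\|_{M^\lambda}^2=\sup_{x,\ r\le1}r^{-\lambda}\int_{B(x,r)}|F|^2,$$
with functions extended by zero. Convergence *in $M$* means convergence in $M^\lambda$ for all $\lambda<2$.

**Proposition 4.1.** There are random functions $\Phi_\varepsilon$ converging in $C^{1/2-}(\overline D)$, and random fields $\mathbf F_\varepsilon,F_\varepsilon$ on $D$ converging in $M$, with the following property. Multiplication by $e^{\Phi_\varepsilon}$ is an automorphism of $H^1(D)$, and for all $w\in H^1(D)$ and $\beta\in L^\infty(\sigma)$,
$$Q^\beta_\varepsilon(e^{\Phi_\varepsilon}w)=\int_De^{2\Phi_\varepsilon}|\nabla w|^2+P_\varepsilon(w^2)+\int_{\partial D}e^{2\Phi_\varepsilon}(\beta-\beta_\varepsilon+V_\varepsilon)w^2\,d\sigma,$$
where $P_\varepsilon(h)=\int_D(\mathbf F_\varepsilon\cdot\nabla h+F_\varepsilon h)$.

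The proof occupies this section.

### 4.1. The boundary corrector

Put $g=\partial_nX$ on $\partial D$, and define on $\mathbb R^3$
$$Z=-2G*(g\sigma),\qquad N(x)=-\int_{\partial D}\tau(x,z)g(z)\,d\sigma(z),\qquad R=\nabla N.$$
Equivalently, $N=-\frac12G*\operatorname{div}(s\nabla Z)$. For fixed $\varepsilon$ the function $g$ is bounded, so $|\nabla Z|\lesssim_\varepsilon1+|\log d|$ locally. By the Calderón–Zygmund inequality, $Z$ and $N$ belong to $W^{1,p}_{\rm loc}$ for all $p<\infty$.

For test functions $f$ we have $\int\nabla Z\cdot\nabla f=-2\int gf\,d\sigma$. Since $1_D=(1+s)/2$, it follows that
$$\int_D\nabla Z\cdot\nabla f+\int_{\partial D}gf\,d\sigma=\frac12\int s\,\nabla Z\cdot\nabla f=\int R\cdot\nabla f=-\int_{\partial D}g\,Tf\,d\sigma.\tag{4.1}$$
Thus $R$ measures the failure of $\partial_nZ=-g$. The distribution $-\Delta N$ in (4.1) is supported on $\partial D$, and $N$ decays at infinity. Convolving that distribution with $\nabla G$ therefore gives
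$$R(x)=-\int_{\partial D}\kappa_x(z)g(z)\,d\sigma(z),\qquad x\in O\setminus\partial D.\tag{4.2}$$

**Lemma 4.2.** The field $Z$ converges locally in $C^{1/2-}$. For $\gamma<1/2$, the field $d^{1-\gamma}\nabla Z$ converges in $L^\infty(O)$. The field $R$ converges in $M$ on $O$.

*Proof.* By (1.3) and (2.1),
$$\mathbb E|Z(x)-Z(y)|^2\lesssim\|G(x-\cdot)-G(y-\cdot)\|_{L^{4/3}(\sigma)}^2\lesssim|x-y|.$$
By dominated convergence in the covariances, $Z(x)$ converges in $L^2(\mathbb P)$ for each $x$. So does $R(x)$ for $x\notin\partial D$. Kolmogorov's criterion gives the first claim. The second follows because $Z$ is harmonic off $\partial D$.

By (1.3) and (4.2), $\mathbb E|R(x)|^2\lesssim\|\kappa_x\|_{4/3}^2$. Let $Q$ be a dyadic cube of side $r\le1$. Minkowski's inequality, Gaussianity and Lemma 3.1 give
$$\Big\|\int_{Q\cap O}|R_\varepsilon-R_{\varepsilon'}|^2\Big\|_{L^p(\mathbb P)}\lesssim\int_{Q\cap O}\mathbb E|R_\varepsilon-R_{\varepsilon'}|^2\lesssim r^2.$$
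For each $Q$ the middle expression tends to zero. Multiply by $r^{-\lambda}$, take $p$-th powers and sum over $Q$. The sum is dominated by $\sum_{r\le1}r^{-3+(2-\lambda)p}$, which is finite for large $p$. Hence $R$ converges in $M^\lambda$. ∎

Fix a smooth probability density $\phi$ supported in the unit ball of $\mathbb R^3$, and put
$$\widetilde f(x)=\int\phi(y)f(x+d(x)y)\,dy.$$
Then $\widetilde f=f$ on $\partial D$, and $\widetilde f$ is locally Lipschitz if $f$ is smooth. For $\gamma\in(0,1)$, on $O$,
$$|\widetilde f-f|+d\,|\nabla\widetilde f|\lesssim d^\gamma\|f\|_{C^\gamma},\tag{4.3}$$
where the norm is taken on a larger ball.

### 4.2. The identity

Set $\Phi_\varepsilon=W+Z$. It lies in $W^{1,p}(D)$ for some $p>3$, so multiplication by $e^{\pm\Phi_\varepsilon}$ preserves $H^1(D)$.

Let $h\in W^{1,3/2}(\mathbb R^3)$ be an extension of $w^2$ with compact support in $O$. Put
$$\psi=e^{2Z}h,\qquad f=e^{2\widetilde W+2Z}h.$$
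On $\partial D$ we have $f=e^{2\Phi_\varepsilon}w^2$. For $u=e^Wv$,
$$|\nabla u|^2=e^{2W}|\nabla v|^2+\nabla W\cdot\nabla(u^2)-|\nabla W|^2u^2.\tag{4.4}$$
Integrating the middle term by parts gives
$$Q_\varepsilon^\beta(u)=\int_D\big(e^{2W}|\nabla v|^2-\zeta v^2\big)+\int_{\partial D}(g+\partial_nY+\beta)u^2\,d\sigma.$$
Apply (4.4) again, to $v=e^Zw$. Then use
$$e^{2\widetilde W}\big(\nabla Z\cdot\nabla\psi-|\nabla Z|^2\psi\big)=\nabla Z\cdot\nabla f-\big(2\nabla Z\cdot\nabla\widetilde W+|\nabla Z|^2\big)f$$
and (4.1), which extends to this $f$ by density. We obtain
$$Q_\varepsilon^\beta(e^{\Phi_\varepsilon}w)=\int_De^{2\Phi_\varepsilon}|\nabla w|^2+\int_{\partial D}\beta f\,d\sigma+\sum_{i=1}^6I_i,\tag{4.5}$$
where
$$\begin{aligned}
I_1&=-\int_D\zeta\psi,& I_2&=\int_D(e^{2W}-e^{2\widetilde W})(\nabla Z\cdot\nabla\psi-|\nabla Z|^2\psi),\\
I_3&=\int e^{2\widetilde W+2Z}R\cdot\nabla h,& I_4&=2\int(R-1_D\nabla Z)\cdot\nabla\widetilde Y\,f,\\
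I_5&=\int_{\partial D}\partial_nY\,f\,d\sigma,& I_6&=\int\Theta f,
\end{aligned}$$
and
$$\Theta=2(R-1_D\nabla Z)\cdot\nabla\widetilde X+(2R-1_D\nabla Z)\cdot\nabla Z.$$

### 4.3. The first five terms

Call a functional of $h$ *good* if it equals $\int_O\mathbf F\cdot\nabla h$ with $\mathbf F$ converging in $M$.

**Lemma 4.3.** Let $h'$ be any of $h,\psi,f$. The following functionals are good:

- (a) $\int Fh'$, if $F$ converges in $L^q(O)$ for all $q<2$;
- (b) $\int\mathbf F\cdot\nabla h'$, if $\mathbf F$ converges in $L^p(O)$ for all $p<\infty$;
- (c) $\int_{\partial D}c\,h'\,d\sigma$, if $c$ is admissible.

*Proof.* Write $h'=\mathfrak e\,h$. By Lemmas 2.1 and 4.2 and by (4.3), the factor $\mathfrak e$ converges uniformly, and $\nabla\mathfrak e$ converges in $L^q(O)$ for all $q<2$.

For (a), we have $\int F\mathfrak e\,h=\int(\nabla G*(1_OF\mathfrak e))\cdot\nabla h$. By HLS, this vector field converges in $L^p(O)$ for all $p<6$. By Hölder's inequality it converges in $M$.

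Part (b) follows from the product rule and (a).

For (c), it suffices by (b) to show that $\nabla G*(c_\varepsilon\sigma)$ converges in each $L^p(O)$. Convolve $(c_\varepsilon-c_0)\sigma$ with the piece $\chi(\cdot/r)\nabla G$. The result has $L^\infty$ norm $\lesssim r^{-\delta}$ and $L^1$ norm $\lesssim r\|c_\varepsilon-c_0\|_{L^1}$. Take $\delta<1/p$, interpolate, and sum over $r\lesssim1$. For random $c$ converging in every $L^p(\sigma)$, apply this along almost surely convergent subsequences. ∎

*Term $I_1$.* On the torus of Lemma 2.1, put $\zeta_0=(1-\Delta)^{-1}\zeta$. It converges in $C^1$, and
$$\int_D\zeta\psi=\int_D(\zeta_0\psi+\nabla\zeta_0\cdot\nabla\psi)-\int_{\partial D}\partial_n\zeta_0\,\psi\,d\sigma.$$
So $I_1$ is good.

*Term $I_2$.* For each $\gamma<1/2$, its two coefficients converge uniformly after division by $d^{2\gamma-1}$ and $d^{3\gamma-2}$, respectively. Parts (b) and (a) apply.

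*Terms $I_3$ and $I_4$.* The first is good by Lemma 4.2. The second is good by (a), because $\nabla\widetilde Y$ converges in every $L^p(O)$ by (4.3).

For the remaining terms we use the following observation. Let $S_\varepsilon(x)$ lie in the second chaos and converge in $L^2(\mathbb P)$ for almost every $x$. Suppose that $\mathbb E|S_\varepsilon(x)|^2$ has an $\varepsilon$-independent majorant in $L^{p/2}(O)$. Then $S_\varepsilon$ converges in $L^p(O)$, by hypercontractivity and dominated convergence. In both applications below, the bounds also hold for the cross-covariances of two regularisations. Dominated convergence in those covariances gives the required convergence in $L^2(\mathbb P)$.

*Term $I_5$.* The covariance of $A$ is $2|\Gamma|^2\lesssim|x|^{-2}$, with compact support, and $|\nabla K|*|\nabla K|\lesssim|x|^{-1}$. So the covariance of $\nabla Y$ is $O(1+|\log|x||)$. For $z\in\partial D$ we have $|\nabla G(x-z)|\lesssim d(x)^{-\delta}|x-z|^{\delta-2}$. Hence $\nabla G*(\partial_nY\,\sigma)(x)$ has variance $O(d(x)^{-2\delta})$ for every small $\delta>0$. This field converges in every $L^p(O)$, so $I_5$ is good by (b).

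### 4.4. The critical term

*Fluctuations.* Each of the fields $\nabla Z(x)$, $R(x)$, $\nabla\widetilde X(x)$ is the integral of $\nabla X$ against a deterministic, $\varepsilon$-independent matrix-valued measure $\mu_x$. For the first two,
$$|\mu_x|(dz)\lesssim d(x)^{-\delta}|x-z|^{\delta-2}\sigma(dz),\tag{4.6}$$
using Lemma 3.1 for $R$. For the third, $|\mu_x|(dz)\lesssim d(x)^{-3}1_{B(x,d(x))}\,dz$. In all three cases,
$$\int|z-y|^{-a}|\mu_x|(dz)\lesssim d(x)^{-\delta}|x-y|^{\delta-a}\qquad(\delta<a\le1).$$
Apply this twice, starting from (2.1). For small $\delta$, every covariance between these fields at $x$ and $y$ is bounded by $C(d(x)d(y))^{-\delta}|x-y|^{2\delta-1}$.

Let $S=\nabla G*(1_O(\Theta-\mathbb E\Theta))$. Wick's formula and HLS in $\mathbb R^3$, with $q=3/(2+2\delta)$, give
$$\mathbb E|S(z)|^2\lesssim\iint_{O^2}\frac{(d(x)d(y))^{-2\delta}\,dx\,dy}{|z-x|^2|z-y|^2|x-y|^{2-4\delta}}\lesssim\Big(\int_O\frac{d(x)^{-2\delta q}}{|z-x|^{2q}}\,dx\Big)^{2/q}.$$
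Since $2q<3$, Young's inequality puts the right side in $L^{p/2}(O)$ whenever $p\ge2$ and $2\delta p<1$. So $S$ converges in every $L^p(O)$, and $\int(\Theta-\mathbb E\Theta)f=\int S\cdot\nabla f$ is good.

*Expectation.* By (4.1), the field $J=R-\frac12s\nabla Z$ is divergence free. Since $R-1_D\nabla Z=J-\frac12\nabla Z$,
$$\Theta=J\cdot\nabla(2\widetilde X+Z)+\nabla Z\cdot\nabla\big(N-\widetilde X-\tfrac12Z\big).$$
Now use $\operatorname{div}J=0$ and $\Delta Z=2g\sigma$. On $\partial D$ we have $\mathbb E[g\widetilde X]=\mathbb E[gX]=0$ by stationarity, and $\mathbb E[g(2N-Z)]=\Sigma_\varepsilon$ by definition. Therefore, as distributions on $O$,
$$\mathbb E\Theta=\operatorname{div}\mathbf T-\Sigma_\varepsilon\sigma,\qquad\mathbf T=\mathbb E\Big[(2\widetilde X+Z)J+\big(N-\widetilde X-\tfrac12Z\big)\nabla Z\Big].$$

The covariance of $g(z)$ with $\widetilde X(x)$ is bounded, since $\nabla(K*K)$ is bounded. Its covariance with $Z(x)$ or $N(x)$ is at most a constant times
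$$\int_{\partial D}|z-y|^{-1}|y-x|^{-1}\,d\sigma(y)\lesssim1+|\log|x-z||.$$
By (4.6), $|\mathbf T|\lesssim d^{-\delta}$ for every $\delta>0$. By dominated convergence, $\mathbf T$ converges pointwise off $\partial D$, and hence in every $L^p(O)$.

Lemmas 3.3 and 4.3 now show that
$$I_6+\int_{\partial D}(\beta_\varepsilon-V_\varepsilon)f\,d\sigma$$
is good.

*Conclusion.* Choose $h$ to be the extension of $w^2$ given by a partition of unity and the reflections $(x',x_3)\mapsto(x',2\varphi(x')-x_3)$. These maps are bi-Lipschitz. After a change of variables, every good functional therefore takes the form $\int_D(\mathbf F\cdot\nabla(w^2)+Fw^2)$, with coefficients converging in $M$. Together with (4.5), this proves Proposition 4.1. ∎

## 5. Proofs of Theorems 1 and 2

Every sequence of values of $\varepsilon$ tending to zero has a subsequence along which the data in Proposition 4.1 converge almost surely. It therefore suffices to argue deterministically along such a subsequence. Constants may now depend on the realisation.

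Write $a_\varepsilon=e^{2\Phi_\varepsilon}$. Under the substitution $u=e^{\Phi_\varepsilon}w$, all our forms become
$$q_\varepsilon(w)=\int_Da_\varepsilon|\nabla w|^2+P_\varepsilon(w^2)+\int_{\partial D}a_\varepsilon U_\varepsilon w^2\,d\sigma,\tag{5.1}$$
with $0\le U_\varepsilon\le U\le\infty$ and $U_\varepsilon\to U$ almost everywhere. The cases are as follows.

- If $b$ is finite, we absorb $b_\varepsilon a_\varepsilon\sigma$ into $P_\varepsilon$ by Lemma 4.3(c). Then $(U_\varepsilon,U)=(V_\varepsilon,V)$ for the first family and $(0,0)$ for the second.
- If $b=\infty$, then $U_\varepsilon$ is $b_\varepsilon+V_\varepsilon$ or $b_\varepsilon$, and $U=\infty$.
- For $\mathcal H_\varepsilon^{\rm Dir}$, we take $U_\varepsilon=U=\infty$.

Let $q$ be the form (5.1) built from the limiting data, on the domain $\{w\in H^1(D):\int Uw^2\,d\sigma<\infty\}$.

### A form bound

Extend $w\in H^1(D)$ to $H^1(\mathbb R^3)$, and let $E_rw$ be its average over dyadic cubes of side $r\le1$. If $\|F\|_{M^{3/2}}\le1$, then Poincaré's inequality on each cube gives
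$$\|F(E_{r/2}w-E_rw)\|_2\lesssim r^{1/4}\|w\|_{H^1}.$$
Also $\|FE_rw\|_2\lesssim r^{-3/4}\|w\|_2$. Summing over the scales below $r$ and optimising in $r$ yields
$$\|Fw\|_2\lesssim\|F\|_{M^{3/2}}\|w\|_{H^1}^{3/4}\|w\|_2^{1/4},\qquad|P_\varepsilon(w^2)|\lesssim\|w\|_{H^1}^{7/4}\|w\|_2^{1/4}.\tag{5.2}$$
Consequently, for large $\Lambda$,
$$q_\varepsilon(w)+\Lambda\int_Da_\varepsilon w^2\asymp\|w\|_{H^1}^2+\int_{\partial D}U_\varepsilon w^2\,d\sigma,\tag{5.3}$$
uniformly in $\varepsilon$, and likewise for $q$. Thus $u\mapsto q(e^{-\Phi}u)$ is a densely defined closed form that is bounded below. Its operator $\mathcal H$ has compact resolvent.

### Proof of Theorem 1

Suppose $w_\varepsilon\rightharpoonup w$ in $H^1(D)$. Then $w_\varepsilon\to w$ in $L^2(D)$ and in $L^2(\sigma)$. By (5.2), $\mathbf F_\varepsilon w_\varepsilon$ and $F_\varepsilon w_\varepsilon$ converge strongly in $L^2$, so $P_\varepsilon(w_\varepsilon^2)\to P(w^2)$. Weak lower semicontinuity and Fatou's lemma now give
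$$\liminf q_\varepsilon(w_\varepsilon)\ge q(w).$$
For a fixed $w$ in the domain of $q$, dominated convergence gives $q_\varepsilon(w)\to q(w)$.

Let $f_\varepsilon\rightharpoonup f$ in $L^2(D)$, and write $(\mathcal H_\varepsilon+\Lambda)^{-1}f_\varepsilon=e^{\Phi_\varepsilon}w_\varepsilon$. Then $w_\varepsilon$ minimises
$$q_\varepsilon(w)+\Lambda\int_Da_\varepsilon w^2-2\int_Df_\varepsilon e^{\Phi_\varepsilon}w.$$
By (5.3), the $w_\varepsilon$ are bounded in $H^1$. By the two properties just proved, every weak limit point is the unique minimiser of the limiting functional. Hence
$$(\mathcal H_\varepsilon+\Lambda)^{-1}f_\varepsilon\to(\mathcal H+\Lambda)^{-1}f\quad\text{strongly in }L^2.$$
This holds for every weakly convergent sequence, and the limiting resolvent is compact. The resolvents therefore converge in norm.

The limiting data do not depend on $\rho$, and $U=\infty$ gives the domain $H_0^1(D)$. This proves parts 1 and 2.

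For finite $b$ and $b'$, the limiting forms have the same domain and differ by $(b-b')\int_{\partial D}e^{2\Phi}w^2\,d\sigma$. On $H_0^1(D)$ they all equal the Dirichlet form. So they coincide with it if their domain is $H_0^1(D)$.

Otherwise the domain contains some $w$ with nonzero trace, and the forms are pairwise distinct. If $b_\varepsilon\to-\infty$, the Rayleigh quotient of $e^{\Phi_\varepsilon}w$ tends to $-\infty$. This proves part 3. ∎

### Proof of Theorem 2

Part 1 follows from Theorem 1, the uniform lower bound (5.3) and the Trotter–Kato theorem.

For the other parts we bound the eigenfunctions uniformly in $\varepsilon$. Let $e^{\Phi_\varepsilon}w$ be an eigenfunction with eigenvalue $\lambda$. For every $\eta$ in the form domain,
$$\int_Da_\varepsilon\nabla w\cdot\nabla\eta+P_\varepsilon(w\eta)+\int_{\partial D}a_\varepsilon U_\varepsilon w\eta\,d\sigma=\lambda\int_Da_\varepsilon w\eta.\tag{5.4}$$

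**Supremum bound.** We use Moser iteration. For $p\ge2$ and $L>0$, take
$$\eta=w\min(|w|,L)^{p-2},\qquad f=w\min(|w|,L)^{p/2-1}.$$
Then $w\eta=f^2$ and $\nabla w\cdot\nabla\eta\ge\frac2p|\nabla f|^2$. The boundary term in (5.4) is nonnegative. Hence (5.2) gives $\|f\|_{H^1}^2\lesssim p^8\langle\lambda\rangle\|f\|_2^2$. By Sobolev embedding, letting $L\to\infty$,
$$\|w\|_{3p}\le(Cp^8\langle\lambda\rangle)^{1/p}\|w\|_p.$$
Iterating with $p=2\cdot3^j$ gives
$$\|w\|_\infty\lesssim\langle\lambda\rangle^{3/4}\|w\|_2.\tag{5.5}$$

**Hölder bound.** Consider the following decay property, for $x\in\overline D$ and small $r$. If $h$ is harmonic in $D\cap B(x,r)$ with weak Neumann condition on $\partial D\cap B(x,r)$, then
$$\int_{D\cap B(x,t)}|\nabla h|^2\lesssim(t/r)^{1+2\alpha_0}\int_{D\cap B(x,r)}|\nabla h|^2\qquad(t\le r).\tag{5.6}$$
It is known in the following cases.

- For interior balls it holds with $\alpha_0=1$.
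- On a Lipschitz domain it holds for some $\alpha_0>0$, by flattening, even reflection and the De Giorgi–Nash theorem.
- On a $C^1$ domain it holds for every $\alpha_0<1$, because the reflected coefficients are uniformly close to the identity on small balls.
- On a convex domain it holds with $\alpha_0=1$. Indeed, [BL, Theorem 1.1] gives $\sup_{D\cap B(x,r/4)}|\nabla h|^2\lesssim r^{-3}\int_{D\cap B(x,r)}|\nabla h|^2$ for $x\in\partial D$.

Let $\alpha_D$ be the minimum of $1/2$ and the supremum of the valid exponents $\alpha_0$.

In the setting of part 3 we may assume $U_\varepsilon=0$. Indeed, if $V$ lies in every $L^p(\sigma)$, then $a_\varepsilon V_\varepsilon$ converges in every $L^p(\sigma)$ and can be absorbed into $P_\varepsilon$.

Fix $\alpha<\alpha_D$, a valid exponent $\alpha_0>\alpha$, and $\mu=1+2\alpha<2$. Normalise $\|w\|_\infty=1$ and put $E(r)=\int_{D\cap B(x,r)}|\nabla w|^2$. Let $h$ minimise the Dirichlet integral among functions in $H^1(D)$ that equal $w$ outside $B(x,r)$, and put $\eta=w-h$. Then $|\eta|\le2$ and $\|\nabla\eta\|_2^2=\int\nabla w\cdot\nabla\eta\le E(r)$.

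Freeze $a_\varepsilon$ at $x$ in (5.4) and use the $M^\mu$ bounds on the coefficients. This gives
$$\|\nabla\eta\|_2^2\lesssim r^{1/4}E(r)+r^{\mu/2}E(r)^{1/2}+\langle\lambda\rangle r^\mu.$$
Together with (5.6), for every $\delta>0$,
$$E(t)\le C\big((t/r)^{1+2\alpha_0}+r^{1/4}+\delta\big)E(r)+C_\delta\langle\lambda\rangle r^\mu.$$
Also $\|\nabla w\|_2^2\lesssim\langle\lambda\rangle$ by (5.3). Campanato's iteration lemma [Gi, Chapter III, Lemma 2.1] now gives $E(t)\lesssim\langle\lambda\rangle t^\mu$. By Morrey's lemma,
$$\|w\|_{C^\alpha(\overline D)}\lesssim\langle\lambda\rangle^{1/2}\|w\|_\infty.\tag{5.7}$$
For interior balls, $\eta$ has zero trace. So for arbitrary $U_\varepsilon$, the same argument proves (5.7) on each $D'\Subset D$, for every $\alpha<1/2$.

**Heat kernels.** By (5.3) and min–max comparison with the Neumann Laplacian, the eigenvalues satisfy $\lambda_k\ge ck^{2/3}-C$, uniformly in $\varepsilon$. Let $u_k$ be the normalised eigenfunctions. By (5.5) and (5.7), the kernels
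$$\sum_k\lambda_k^j\,e^{-t\lambda_k}u_k(x)u_k(y),\qquad j\ge0,$$
are bounded in $L^\infty$ and in all the asserted Hölder spaces. The bounds are uniform in $\varepsilon$ and locally uniform in $t>0$.

The corresponding operators converge in norm by Theorem 1, and they are bounded in trace norm. They therefore converge in Hilbert–Schmidt norm, which means that the kernels converge in $L^2(D\times D)$. Interpolation with the uniform bounds proves parts 2 and 3. ∎

## 6. Proof of Theorem 3

**Part 1.** In a chart, integrating (1.2) in the vertical direction gives
$$V(x,\varphi(x))\lesssim1+\int_{|u|<\ell}|p_u(x)-\nabla\varphi(x)\cdot\bar u|^2\,\frac{du}{|u|^2}.$$
For the domains in question, $\nabla\varphi$ has bounded variation or is Hölder continuous. Hence $\|\nabla\varphi(\cdot+u)-\nabla\varphi\|_{L^1}\lesssim|u|^\alpha$ for some $\alpha>0$.

The function $p_u-\nabla\varphi\cdot\bar u$ is therefore bounded, with $L^1$ norm $O(|u|^\alpha)$. Minkowski's inequality gives
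$$\|V\|_{L^p}\lesssim1+\int_{|u|<\ell}|u|^{\alpha/p-2}\,du<\infty.$$
Traces of $H^1(D)$ functions lie in $L^4(\sigma)$, so $\mathcal D_V=H^1(D)$.

**Part 2.** Let $V(D,x,\nu)$ denote the integral (1.2) with $\varepsilon=0$ and with $n(x)$ replaced everywhere by a unit vector $\nu$. It has two properties.

- By Fatou's lemma, it is jointly lower semicontinuous when $x$ and $\nu$ converge and the indicators of the domains converge almost everywhere.
- If $D$ is $C^1$, $x\in\partial D$ and $\nu\ne n(x)$, then it is infinite. Indeed, the region of integration contains a truncated open cone at $x$ on which $|\nu\cdot(z-x)|\gtrsim|z-x|$.

For positive $f\in C^1(S^2)$, let $V^f(\omega)$ be the potential of $D_f$ at $f(\omega)\omega$, and put
$$\Psi(f)=\int_{S^2}e^{-V^f(\omega)}\,d\omega.$$
By the first property, $\Psi$ is upper semicontinuous. So $\{\Psi<\delta\}$ is open for each $\delta>0$. We show that it is also dense.

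Given $f$ and a small $\eta>0$, put
$$f_j(\omega)=f(\omega)+\eta j^{-1}\sin(j\omega_1).$$
Then $\|f_j-f\|_{C^1}\lesssim\eta$, and $f_j\to f$ uniformly. Let
$$S_j=\{\omega:|\cos(j\omega_1)|\,|\nabla_{S^2}\omega_1|\ge c\},$$
with $c>0$ so small that $S^2\setminus S_j$ has measure less than $\delta/2$ for all $j\ge1$.

Fix $\omega$. Along the indices $j$ with $\omega\in S_j$, every limit point of the normals of $D_{f_j}$ at $f_j(\omega)\omega$ differs from the normal of $D_f$ at $f(\omega)\omega$. The two properties then give $1_{S_j}(\omega)e^{-V^{f_j}(\omega)}\to0$. By dominated convergence, $\limsup_j\Psi(f_j)\le\delta/2$. This proves density.

By Baire's theorem, $\{\Psi=0\}$ is a dense $G_\delta$ set. For $f$ in this set, $V=\infty$ almost everywhere, so $\mathcal D_V=H_0^1(D_f)$. Theorem 1(3) completes the proof. ∎

**Remark (a position-dependent counterterm is unavoidable in general).** Take $\rho$ radial. Let $f$ be constant on one cap of $S^2$ and equal to a function from Theorem 3(2) on another. Finiteness of $V$ is a local property. So $\mathcal D_V\ne H_0^1(D_f)$, but every element of $\mathcal D_V$ has zero trace over the second cap. By Theorem 1, any choice of constant Robin coefficients then has a subsequence along which either the lowest eigenvalue diverges, or the operators converge to a limit with Dirichlet condition over that cap. The correction $-V_\varepsilon$ avoids both outcomes.
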